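\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Non-split extensions and 3-manifold groups]{Strongly converging unitary representations for non-split extensions and 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is PFF if it has unitary representations with finite image that converge strongly to the regular representation. We prove that every finitely generated, residually finite, exact group is the quotient of a PFF group by a locally finite normal subgroup. If $F$ is free of finite rank and $F/R$ is linear, then $F/[R,R]$ is PFF, although $F/R$ need not be. We also construct a non-amenable torsion PFF group. These results come from a localization principle, which also bounds the norm of a random signing of any bounded degree graph on $n$ vertices in terms of its balls of radius $O(\log\log n)$. Finally, we show that the fundamental group of every compact 3-manifold is PFF.
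\end{abstract}
\maketitle

\section{Introduction}

A sequence of maps $\rho_n$ from a countable group $G$ to unitary groups $U(d_n)$ \emph{converges strongly} if $\|\rho_n(z)\|\to\|\lambda_G(z)\|$ for every $z\in\C[G]$, where $\lambda_G$ is the regular representation. Haagerup and Thorbj{\o}rnsen \cite{HT} found the first such sequences for free groups, and Bordenave and Collins \cite{BC} obtained them from permutations. The surveys \cite{Ma,vH} describe the applications to operator algebras, spectral gaps and minimal surfaces.

We use the following three properties, as in \cite{GKM}. The group $G$ is
\begin{enumerate}
\item \emph{MF} if it has a strongly converging sequence that is asymptotically multiplicative in norm;
\item \emph{PMF} if it has a strongly converging sequence of homomorphisms;
\item \emph{PFF} if it has a strongly converging sequence of homomorphisms with finite images.
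\end{enumerate}
Some authors also require convergence of normalized traces. This holds for the sequences constructed here.

Limit groups \cite{LM} and virtually special groups \cite{MT,GKMP} are PFF. Gao, Kunnawalkam Elayavalli and Mj \cite{GKM} recently treated extensions. They proved, among other results, that $A\rtimes\Lambda$ is PFF when $A$ is finitely generated, amenable and residually finite and $\Lambda$ is exact and PFF. In all these theorems strong convergence is inherited from free groups or from a group already known to have it. In the other direction, $\SL_4(\Z)$ is not PMF \cite{MS}. Since the three properties pass to subgroups, the quotient of a \emph{split} extension must have the property that one wants to prove.

We show that for non-split extensions this restriction disappears. Throughout, $F$ is a free group of finite rank, $R$ is a normal subgroup, and $R^2$ is the subgroup generated by the squares of elements of $R$.

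\begin{thm}\label{thm:exact}
Let $\Lambda=F/R$ be residually finite and exact. Then $F/[R,R]R^2$ is MF, and there is an extension
\[1\to A\to G\to\Lambda\to1\]
with $A$ locally finite and $G$ finitely generated and PFF.
\end{thm}

The theorem applies to finitely generated linear groups, mapping class groups, $\operatorname{Aut}(\mathbb F_n)$ and residually finite hyperbolic groups. If $\Lambda$ has property (T), then no finite index subgroup of $G$ maps onto $\Z$. Hence no such subgroup has a nontrivial homomorphism to a right-angled Artin group.

A mild quantitative hypothesis makes exactness unnecessary and gives an abelian kernel. Call a finitely generated group \emph{efficiently residually finite} if there are radii $r_n\to\infty$ and finite quotients $Q_n$, injective on the ball of radius $r_n$, such that
\[|Q_n|\le\exp\exp(o(r_n)).\]
Finitely generated linear groups have this property, even with $|Q_n|\le\exp(O(r_n))$ \cite{BRC}.

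\begin{thm}\label{thm:abelian}
If $F/R$ is efficiently residually finite, for instance linear, then $F/[R,R]$ and $F/[R,R]R^2$ are PFF.
\end{thm}

The proof uses no earlier strong convergence theorem. For $R=1$ it is a short proof that free groups are PFF.

\begin{col}\label{col:examples}
\leavevmode
\begin{enumerate}
\item There is a finitely generated PFF group with an abelian normal subgroup whose quotient is not PMF.
\item There is a two-generated, non-amenable, torsion PFF group.
\end{enumerate}
\end{col}

The second item shows that a non-amenable PFF group need not contain a free subgroup, or even an element of infinite order.

Theorem \ref{thm:abelian} rests on a random matrix estimate that assumes nothing about the local structure of the underlying graph. Its simplest case is the following. A \emph{random signing} multiplies the edges in the adjacency matrix by independent uniform signs.

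\begin{thm}\label{thm:signs}
For all $\Delta\ge1$ and $\epsilon>0$ there is $C$ with the following property. Let $X$ be a graph with $n\ge3$ vertices and degrees at most $\Delta$. Let $\varrho$ be the largest spectral radius of a subgraph induced on a ball of radius $C\log\log n$. Then a random signing of $X$ has norm at most $\varrho+\epsilon$ with probability at least $1-1/n$.
\end{thm}

Random signings were studied by Bilu and Linial \cite{BL}. Mohanty, O'Donnell and Paredes \cite{MOP} proved the bound $2\sqrt{\Delta-1}+\epsilon$ for regular graphs in which each ball of radius $\gg(\log\log n)^2$ contains at most one cycle. O'Donnell and Wu \cite{OW} extended this to matrix polynomials. Theorem \ref{thm:signs} allows arbitrary balls, and its radius has the optimal order. Indeed, take a disjoint union of copies of a $\Delta$-regular graph, $\Delta\ge3$, with about $c\log n$ vertices and girth of order $\log\log n$. For small $c$, with high probability some copy receives only plus signs.

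Our last theorem is a permanence result. A subgroup is \emph{separable} if it is an intersection of finite index subgroups.

\begin{thm}\label{thm:trees}
Let a countable residually finite group $G$ act without inversions on trees $T_1,\dots,T_m$, $m\ge0$, with separable edge stabilizers. Let $\varphi:G\to P$ be a homomorphism to a PFF group. Suppose that
$\ker\varphi\cap G_{v_1}\cap\dots\cap G_{v_m}$
is amenable for all vertices $v_i\in T_i$. Then $G$ is PFF.
\end{thm}

For $m=0$ this says that every residually finite amenable-by-PFF group is PFF, with no exactness or splitting assumption. For $m=2$ it covers the closed graph manifolds that have no metric of nonpositive curvature. Their groups are not virtually special \cite{Liu} and are not covered by \cite{GKMP}.

\begin{col}\label{col:3mfd}
The fundamental group of every compact connected 3-manifold is PFF.
\end{col}

Here is the idea behind Theorems \ref{thm:exact}, \ref{thm:abelian} and \ref{thm:signs}. Averaging the $2k$-th moment over the signs produces a walker that switches a lamp on each edge it crosses. The lit edges contain a path leading away from the walker, and there are only $O(k)$ of them. Weighting them by an exponentially decaying function of the distance gives a probability measure that barely changes when the walker moves. This measure is concentrated within distance $O(\log k)$ of the walker. Such measures localize operator norms, and $k$ need only be of order $\log n$. For Theorem \ref{thm:exact} we colour the edges and let lamps of the same colour generate a free product. We then record only the most recent lamp of each colour, so that the number of recorded lamps does not depend on the size of the graph.

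Several ingredients are borrowed. Lemma \ref{lem:schur} is the argument by which property A implies operator norm localization \cite{CTWY,Sa}. The lamp picture is the Magnus embedding, and the related walls in homology covers appear in \cite{AGS}. The group $G$ in Theorem \ref{thm:exact} is a diagonal product in the style of B.~H.~Neumann. Theorem \ref{thm:trees} combines the use of virtually free quotients in \cite{GKMP} with the usual almost invariant measures on trees \cite[\S5.2]{BO}.

We prove nothing about the quotient $\Lambda$ itself in Theorem \ref{thm:exact}. In particular, we do not decide whether all mapping class groups are MF. We also leave open whether $F/[R,R]$ is PFF for every residually finite $F/R$.

\section{Proof of main results}

\subsection{Localizing operator norms}

We use the following facts from \cite{GKMP}. PFF passes to subgroups and to finite index overgroups, and virtually free groups are PFF. Direct and free products of two PFF groups are PFF if one factor is exact. We also use that representations induced from amenable subgroups are weakly contained in the regular representation.

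\begin{lem}\label{lem:upper}
Let $G$ be residually finite. Let $\rho_n:G\to U(d_n)$ be asymptotically multiplicative maps with $\limsup_n\|\rho_n(z)\|\le\|\lambda_G(z)\|$ for all $z\in\C[G]$. Then $G$ is MF. If the $\rho_n$ are homomorphisms with finite image, then $G$ is PFF.
\end{lem}

\begin{proof}
The $\rho_n$ define a $*$-homomorphism $C^*_r(G)\to\prod\M_{d_n}/\bigoplus\M_{d_n}$, so the assumed inequality also holds with matrix coefficients. By Fell's absorption principle it therefore holds for $\lambda_Q\otimes\rho_n$, for any fixed finite quotient $Q$ of $G$.

Choose finite quotients $Q_j$ such that each $g\neq1$ survives in $Q_j$ for large $j$. If $n_j$ grows fast enough, the maps $\sigma_j=\lambda_{Q_j}\otimes\rho_{n_j}$ still satisfy the hypotheses. Their normalized traces converge to the canonical trace $\tau$. Thus $\liminf_j\|\sigma_j(z)\|^{2k}\ge\tau((z^*z)^k)$ for all $k$, which gives $\liminf_j\|\sigma_j(z)\|\ge\|\lambda_G(z)\|$.
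\end{proof}

Finitely many polynomials, scaled to have reduced norm one, can be placed on the diagonal of a single matrix. By a diagonal argument, it is therefore enough to verify the upper bound for one $z\in\M_D\otimes\C[G]$ and one error $\epsilon$ at a time.

For an operator $T$ on $\ell^2(Y;\cH)$ and $B\subset Y$, let $T|_B$ denote the compression to $\ell^2(B;\cH)$.

\begin{lem}\label{lem:schur}
Let $T=(T(y',y))$ act on $\ell^2(Y;\cH)$, and suppose the norms of its entries sum to at most $M$ in every row and column. Let $u_y\in\ell^2(V)$, $y\in Y$, be nonnegative vectors of norm at most $1$. Assume that $\langle u_y,u_{y'}\rangle\ge1-\eta$ whenever $T(y',y)\ne0$. Then
\[\|T\|\le\sup_{v\in V}\|T|_{Y_v}\|+\eta M,\qquad Y_v=\{y:u_y(v)\ne0\}.\]
\end{lem}

\begin{proof}
Define a contraction $J:\ell^2(Y;\cH)\to\ell^2(Y;\cH)\otimes\ell^2(V)$ by $J(\delta_y\otimes\xi)=\delta_y\otimes\xi\otimes u_y$. Its range lies in $\bigoplus_v\ell^2(Y_v;\cH)\otimes\delta_v$, so $\|J^*(T\otimes1)J\|\le\sup_v\|T|_{Y_v}\|$. The entries of $J^*(T\otimes1)J$ are $\langle u_y,u_{y'}\rangle T(y',y)$. By the Schur test, it differs from $T$ by at most $\eta M$ in norm.
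\end{proof}

Graphs may have loops and multiple edges. For a path $\gamma$, let $[\gamma]$ be the set of edges it traverses an odd number of times. For a set of edges $w$, let $V(w)$ be the set of their endpoints, and let $\partial w$ be the set of vertices of odd degree in $w$. The next lemma is the main step.

\begin{lem}\label{lem:string}
Let $(V,E)$ be a finite graph, let $\ell,L,t\ge1$, and let
\[r\ge\ell+t\log\big(t(4L+1)\big).\]
To each $x\in V$ and $w\subset E$ with $|w|\le L$ one can assign a nonnegative vector $u_{x,w}\in\ell^2(V)$ of norm at most $1$, supported in the ball $B(x,r)$, so that the following holds. Let $\gamma$ be a path of length at most $\ell$ from $x$ to $x'$. Let $f$ be a set of at most $\ell$ edges whose endpoints are at distance at least $t\log t$ from both $x$ and $x'$. If $w'=w\sd[\gamma]\sd f$ and $|w'|\le L$, then
\[\langle u_{x,w},u_{x',w'}\rangle\ge1-8\ell/t.\]
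\end{lem}

\begin{proof}
Put $\theta=e^{-1/t}$ and $K=(1-\theta)^{-1}\ge t$. Given $(x,w)$, define
\[Z=\partial w\sd\{x\},\qquad c=1_{V(w)}+K1_Z,\qquad m(v)=\theta^{d(x,v)}c(v),\qquad |m|=\sum_vm(v).\]

We claim that $|m|\ge K$. This is clear if $x\in Z$. Otherwise $x$ has odd degree in $w$, so a path in $w$ joins $x$ to another vertex $o$ of odd degree, and $o\in Z$. This path has a vertex at each distance $0,\dots,d(x,o)-1$ from $x$. Hence
\[|m|\ge\sum_{j<d(x,o)}\theta^j+K\theta^{d(x,o)}=K.\]
Since $\sum_vc(v)\le2L+K(2L+1)\le K(4L+1)$, we also have
\begin{equation}\label{eq:tail}
\sum_{v\notin B(x,r-\ell)}m(v)\le\theta^{r-\ell}K(4L+1)\le|m|/t.
\end{equation}
Set $u_{x,w}=1_{B(x,r)}\sqrt{m/|m|}$.

Let $Z',c',m'$ be the objects attached to $(x',w')$. By symmetry we may assume $|m|\ge|m'|$. As $\partial[\gamma]=\{x\}\sd\{x'\}$, we have $Z'=Z\sd\partial f$. So $|c-c'|$ is at most $2K$ on $V(f)$, at most $1$ on the other vertices of $\gamma$, and zero elsewhere. On $V(f)$ we have $\theta^{d(x,v)}\le1/t$. Therefore
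\begin{equation}\label{eq:change}
\sum_v\theta^{d(x,v)}|c(v)-c'(v)|\le\ell+1+4\ell K/t\le6\ell|m|/t.
\end{equation}
Using $d(x',v)\le d(x,v)+\ell$, and then \eqref{eq:tail} and \eqref{eq:change}, we get
\[\langle u_{x,w},u_{x',w'}\rangle\ge\frac{\theta^{\ell/2}}{|m|}\sum_{v\in B(x,r-\ell)}\theta^{d(x,v)}\min(c(v),c'(v))\ge\theta^{\ell/2}\Big(1-\frac{7\ell}t\Big).\]
Since $1-\ell/(2t)\le\theta^{\ell/2}\le1$, the right side is at least $1-8\ell/t$.
\end{proof}

\begin{prop}\label{prop:random}
Let $(V,E)$ be a finite graph and $\ell\ge1$. Let $(\gamma_i)$ be a finite family of paths of length at most $\ell$, with $\gamma_i$ going from $x_i$ to $y_i$. Let $a_i\in\M_D$ satisfy $\sum_{x_i=x}\|a_i\|\le M$ and $\sum_{y_i=x}\|a_i\|\le M$ for all $x\in V$. For $\omega\in\{\pm1\}^E$ put
\[A_\omega=\sum_i\Big(\prod_{e\in[\gamma_i]}\omega_e\Big)\,a_i\otimes e_{y_i,x_i}\in\M_D\otimes B(\ell^2V).\]
Let $k\ge1$ be an integer, $t\ge1$, and $r\ge\ell+t\log(t(8k\ell+1))$. For uniformly random $\omega$,
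\[\E\|A_\omega\|^{2k}\le D|V|\Big(\max_{v,\omega'}\|A_{\omega'}|_{B(v,r)}\|+8\ell M/t\Big)^{2k}.\]
\end{prop}

\begin{proof}
The Fourier transform on $\{\pm1\}^E$ turns $\bigoplus_\omega A_\omega$ into the operator $\tilde A$ on $\ell^2(V\times2^E;\C^D)$ given by
\[\tilde A(\delta_{(x,w)}\otimes\xi)=\sum_{x_i=x}\delta_{(y_i,\,w\sd[\gamma_i])}\otimes a_i\xi.\]
If $(\xi_j)$ is an orthonormal basis of $\C^D$, then
\[\E\operatorname{Tr}(A_\omega^*A_\omega)^k=\sum_{x,j}\big\langle(\tilde A^*\tilde A)^k(\delta_{(x,\emptyset)}\otimes\xi_j),\ \delta_{(x,\emptyset)}\otimes\xi_j\big\rangle.\]
Each application of $\tilde A$ or $\tilde A^*$ changes $w$ by at most $\ell$ edges. We may thus replace $\tilde A$ here by its compression $T$ to $Y=\{(x,w):|w|\le2k\ell\}$. This gives $\E\|A_\omega\|^{2k}\le D|V|\,\|T\|^{2k}$.

Apply Lemma \ref{lem:schur} to $T$, using the vectors of Lemma \ref{lem:string} with $L=2k\ell$ and $f=\emptyset$. We have $Y_v\subset B(v,r)\times2^E$. The compression of $\tilde A$ to the latter set is unitarily equivalent to $\bigoplus_\omega A_\omega|_{B(v,r)}$, and the estimate follows.
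\end{proof}

\subsection{Twisted Cayley graphs}

Let $S$ be a basis of $F$. For a quotient $H$ of $F$, the graph $\Cay(H)$ has vertex set $H$ and an edge $(x,s)$ from $x$ to $sx$ for each $x\in H$ and $s\in S$. Suppose its edges are labelled by self-adjoint unitaries $U_e$ on $\cH$. These labels define a representation of $F$ on $\ell^2(H;\cH)$ by
\[\pi_U(s)(\delta_x\otimes\xi)=\delta_{sx}\otimes U_{(x,s)}\xi.\]
A word $g$ moves $\delta_x$ along the path from $x$ to $gx$ that spells $g$, and applies the labels of that path in order.

In the next two proofs, $\Lambda=F/R$ and $z=\sum_ga_g\otimes g\in\M_D\otimes\C[F]$ is supported on words of length at most $\ell$, where $\ell\ge1$. We put $M=\sum_g\|a_g\|$.

Let $Q$ be a quotient of $\Lambda$ that is injective on the ball of radius $r+\ell$. Let $\tilde U$ be the pullback to $\Cay(\Lambda)$ of a labelling $U$ of $\Cay(Q)$. Each ball $B(v,r)$ in $Q$ lifts bijectively to a ball in $\Lambda$. Two of its points satisfy $gx=y$ with $|g|\le\ell$ if and only if their lifts do. Hence
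\begin{equation}\label{eq:lift}
\|\pi_U(z)|_{B(v,r)}\|\le\|\pi_{\tilde U}(z)\|.
\end{equation}

\begin{lem}\label{lem:magnus}
Let $N$ be $F/[R,R]$ or $F/[R,R]R^2$.
\begin{enumerate}
\item For every labelling $\omega$ of $\Cay(\Lambda)$ by signs, $\|\pi_\omega(z)\|\le\|\lambda_N(z)\|$.
\item If $\Lambda$ is residually finite, so is $N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The representation $\pi_\omega$ is induced from a character $R\to\{\pm1\}$. So it factors through $N$ and is induced from an abelian subgroup of $N$.

(2) It suffices to separate the nontrivial elements of $N$ represented by some $g\in R$. The loop spelling $g$ is nonzero in $H_1(\Cay(\Lambda);\Z/p)$ for some prime $p$, and we can take $p=2$ in the second case. Choose a finite quotient $F/K$ of $\Lambda$ that is injective on the vertices of this loop. The loop stays nonzero in $H_1(\Cay(F/K);\Z/p)=K/[K,K]K^p$. Thus $g$ survives in $F/[K,K]K^p$, which is a finite quotient of $N$.
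\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Put $N=F/[R,R]R^2$. Fix $z$ as above, $\epsilon>0$ and $b_0\ge1$. We first construct a finite-dimensional representation $\pi$ of $F$ with finite image such that
\begin{equation}\label{eq:goal}
\|\pi(z)\|\le\|\lambda_N(z)\|+2\epsilon M+\epsilon,\qquad \pi(g)=1\ \text{ for } g\in[R,R]R^2,\ |g|\le b_0.
\end{equation}

\emph{Choice of constants.} Take $t\ge1$ with $8\ell/t\le\epsilon$. Exactness of $\Lambda$ is equivalent to property A \cite[Ch.~5]{BO}. So there are $r_0$ and nonnegative unit vectors $\zeta_x\in\ell^2(\Lambda)$, supported in $B(x,r_0)$, with $\langle\zeta_x,\zeta_{x'}\rangle\ge1-\epsilon$ whenever $d(x,x')\le\ell$. Put
\[b=\max\{b_0,\ \ell+t\log t,\ 2(r_0+\ell)\}.\]
For any finite quotient $Q$ of $F$, we can greedily colour the edges of $\Cay(Q)$ so that distinct edges with endpoints at distance at most $b$ have different colours. The number $L$ of colours needed depends only on $b$ and $|S|$. Put $r=\ell+t\log(t(4L+1))$. Now choose a finite quotient $Q$ of $\Lambda$ that is injective on the ball of radius $r+\ell$, and fix such a colouring of $\Cay(Q)$.

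\emph{The labels.} For each colour $c$, let $W_c$ be the free product of groups $\langle\sigma_e\rangle\cong\Z/2$ over the edges $e$ of colour $c$. Put $W=\prod_cW_c$ and $U_e=\lambda_W(\sigma_e)$. For $h=(h_c)\in W$, let $w(h)$ be the set of edges $e$ such that $\sigma_e$ is the leftmost letter of one of the reduced words $h_c$. Then $|w(h)|\le L$.

Multiplying $h$ on the left by $\sigma_e$ either cancels a leftmost letter $\sigma_e$ or creates one. Consequently $w(\sigma_eh)\sd w(h)$ consists of $e$ and at most one other edge, which has the colour of $e$. The endpoints of that other edge are at distance more than $b$ from those of $e$.

Regard $\pi_U(z)$ as an operator on $\ell^2(Q\times W;\C^D)$, and suppose its entry from $(x,h)$ to $(x',h')$ is nonzero. By the previous paragraph, $w(h')=w(h)\sd[\gamma]\sd f$ with $\gamma$ and $f$ as in Lemma \ref{lem:string}. Apply Lemma \ref{lem:schur} with the vectors $u_{x,w(h)}$, and then \eqref{eq:lift}. This gives
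\[\|\pi_U(z)\|\le\max_{v\in Q}\|\pi_U(z)|_{B(v,r)}\|+\epsilon M\le\|\pi_{\tilde U}(z)\|+\epsilon M.\]
A second application of Lemma \ref{lem:schur}, now with the vectors $\zeta_x$, gives
\[\|\pi_{\tilde U}(z)\|\le\sup_{v\in\Lambda}\|\pi_{\tilde U}(z)|_{B(v,r_0)}\|+\epsilon M.\]
The compression on the right involves only edges inside $B(v,r_0+\ell)$. Their images in $\Cay(Q)$ are pairwise equal or differently coloured, so their labels commute. Diagonalizing these labels splits the compression into compressions of operators $\pi_\omega(z)$, where $\omega$ is a labelling of $\Cay(\Lambda)$ by signs. Lemma \ref{lem:magnus} now yields
\[\|\pi_U(z)\|\le\|\lambda_N(z)\|+2\epsilon M.\]

The group $W$ is a finite product of virtually free groups, so it is PFF. Since $\pi_U(z)$ is a matrix over $\C[W]$, we can replace $\lambda_W$ by a finite-dimensional representation with finite image, raising the norm by at most $\epsilon$. The resulting representation $\pi$ of $F$ has finite image.

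If $g\in[R,R]R^2$ and $|g|\le b_0$, then every path in $\Cay(Q)$ spelling $g$ is closed and crosses each edge an even number of times. Its labels commute because $b\ge b_0$. Hence $\pi(g)=1$, and \eqref{eq:goal} holds.

\emph{Conclusion.} A diagonal argument gives representations $\pi_n$ of $F$ with finite image and two properties. First, $\limsup_n\|\pi_n(z)\|\le\|\lambda_N(z)\|$ for all $z$. Second, each element of $[R,R]R^2$ lies in $\ker\pi_n$ for all large $n$. Composing the $\pi_n$ with a set-theoretic section $N\to F$ gives asymptotically multiplicative maps. By Lemmas \ref{lem:magnus}(2) and \ref{lem:upper}, $N$ is MF.

Let $G$ be the image of $F$ in $N\times\prod_n\pi_n(F)$. It is residually finite. The kernel of $G\to N$ lies in $\bigoplus_n\pi_n(F)$, so it is locally finite, and therefore $\|\lambda_N(z)\|\le\|\lambda_G(z)\|$. The $\pi_n$ are representations of $G$, so $G$ is PFF by Lemma \ref{lem:upper}. Finally, the kernel of $G\to\Lambda$ is an extension of the elementary abelian group $R/[R,R]R^2$ by a locally finite group. Hence it is locally finite.
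\end{proof}

\subsection{Proof of Theorem \ref{thm:abelian}}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $N$ be either of the two groups, and let $Q_n,r_n$ witness that $\Lambda$ is efficiently residually finite. For a labelling $\omega$ of $\Cay(Q_n)$ by signs, $\pi_\omega$ takes values in signed permutation matrices. The subgroup $R$ acts by diagonal sign matrices, so $\pi_\omega$ is a representation of $N$ with finite image.

Fix $z$ and $t\ge1$, and put $k=1+\lceil t\log(D|Q_n|)\rceil$ and $r=r_n-\ell$. Since $\log k=o(r_n)$, we have $r\ge\ell+t\log(t(8k\ell+1))$ for large $n$. Apply Proposition \ref{prop:random} to $A_\omega=\pi_\omega(z)$. By \eqref{eq:lift} and Lemma \ref{lem:magnus}(1), every compression to a ball of radius $r$ has norm at most $\|\lambda_N(z)\|$. Hence some $\omega$ satisfies
\[\|\pi_\omega(z)\|\le e^{1/(2t)}\big(\|\lambda_N(z)\|+8\ell M/t\big).\]
As $t$ is arbitrary, Lemmas \ref{lem:magnus}(2) and \ref{lem:upper} finish the proof.
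\end{proof}

\subsection{Proof of Corollary \ref{col:examples}}

We need one consequence of Wise's malnormal special quotient theorem \cite{Wi,AGM}. Let $H$ be hyperbolic and virtually compact special, and let $u\in H$ have infinite order. Then there is $m_0\ge1$ such that $H/\langle\!\langle u^m\rangle\!\rangle$ is hyperbolic and virtually compact special for every positive multiple $m$ of $m_0$. This is the case of that theorem in which one fills the maximal elementary subgroup containing $u$. Virtually compact special groups are linear.

\begin{proof}[Proof of Corollary \ref{col:examples}]
For (1), apply Theorem \ref{thm:abelian} to $F/R=\SL_4(\Z)$ and use \cite{MS}.

For (2), let $F$ have rank two and enumerate it as $u_1,u_2,\dots$. We construct hyperbolic, virtually compact special quotients $F=H_0\to H_1\to\cdots$. Given $H_{k-1}$, use \cite{BRC} to choose $r_k\ge k+4^k|u_k|$ and a finite quotient $Q_k$ of $H_{k-1}$, injective on the ball of radius $r_k$, with $|Q_k|\le\exp\exp(r_k/k)$. If $u_k$ has finite order in $H_{k-1}$, put $H_k=H_{k-1}$. Otherwise put $H_k=H_{k-1}/\langle\!\langle u_k^{m_k}\rangle\!\rangle$. Here $m_k$ is a multiple of $|Q_1|\cdots|Q_k|$, chosen so that $H_k$ is hyperbolic and virtually compact special. Let $I$ be the set of $k$ for which this second case occurs.

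The direct limit $\Lambda=F/R$ is a torsion group. Each $Q_k$ is a quotient of $\Lambda$ and is injective on its ball of radius $r_k$. So $\Lambda$ is efficiently residually finite. For $k\in I$, the elements $u_k^j$ with $0\le j\le4^k$ are distinct in $Q_k$. Hence the order $o_k$ of $u_k$ in $\Lambda$ exceeds $4^k$. Since $o_k$ divides $m_k$, the elements $u_k^{o_k}$, $k\in I$, normally generate $R$.

We check that $\Lambda$ is not amenable by the dimension count of Peterson and Thom \cite{PT}. The cocycles $c:F\to\ell^2(\Lambda)$ form a Hilbert $\Lambda$-module of von Neumann dimension $2$. Such a cocycle descends to $\Lambda$ if and only if
\[(1+u_k+\dots+u_k^{o_k-1})\,c(u_k)=0\qquad(k\in I).\]
The $k$-th expression takes values in the $u_k$-invariant vectors, a module of dimension $1/o_k$. So the cocycles of $\Lambda$ have dimension at least $2-\sum_k4^{-k}=5/3$. The closure of the coboundaries has dimension at most $1$. Thus the first $\ell^2$-Betti number of $\Lambda$ is positive, and $\Lambda$ is not amenable \cite{CG}.

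The group $F/[R,R]R^2$ is therefore a non-amenable torsion group. It is PFF by Theorem \ref{thm:abelian}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:signs}}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
Choose $t\ge1$ so that $e^{1/t}(s+8\Delta/t)\le s+\epsilon$ for all $0\le s\le\Delta$, and put $k=\lceil t\log n\rceil$. Apply Proposition \ref{prop:random} to the oriented edges of $X$, with $a_i=1$, $D=\ell=1$ and $M=\Delta$. The radius $r=C\log\log n$ is admissible if $C$ is large in terms of $t$. Signs cannot increase the norm of a nonnegative matrix, so the maximum in the proposition is $\varrho$. By Markov's inequality,
\[\mathbb P\big(\|A_\omega\|>e^{1/t}(\varrho+8\Delta/t)\big)\le ne^{-2k/t}\le1/n.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:trees}}

\begin{lem}\label{lem:tree}
Let a countable group $G$ act without inversions on a tree $T$, with separable edge stabilizers. Let $\Sigma\subset G$ be finite and $\eta>0$. Then there are a virtually free quotient $\bar G$ of $G$ and probability measures $p(h)$, $h\in\bar G$, on the vertices of $T$ such that
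\[\|p(sh)-s\cdot p(h)\|_1\le\eta\qquad(s\in\Sigma,\ h\in\bar G).\]
\end{lem}

\begin{proof}
We may assume $\Sigma$ is symmetric and contains $1$. Fix a vertex $v_0$ and put $d=\max_{s\in\Sigma}d(v_0,sv_0)$. Choose positive integers $k,J$ with $2d/k+4k/J\le\eta$. Let $B_j$ be the finite subtree spanned by $\Sigma^jv_0$. Then $B_{j-1}\subset sB_j\subset B_{j+1}$ for $s\in\Sigma$ and $j\ge1$.

By separability, there is a finite index normal subgroup $K$ of $G$ such that distinct oriented edges of $B_{J+1}$ lie in distinct $K$-orbits. Indeed, if $e'=ge\ne e$, it suffices that $K$ lie in a finite index subgroup containing $G_e$ but not $g$. Let $K_0$ be generated by the vertex stabilizers in $K$. It is normal in $G$. By Bass--Serre theory \cite[I.5.4]{Se}, $\bar T=K_0\backslash T$ is a tree and $K/K_0$ is free. Put $\bar G=G/K_0$. The map $B_{J+1}\to\bar T$ is locally injective, hence injective.

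For a vertex $y$ of $\bar T$ and a subtree $B\subset B_{J+1}$, let $y_B$ be the vertex of $B$ whose image is nearest to $y$. We have $(sy)_{sB_j}=s\,y_{B_j}$ for $s\in\Sigma$ and $j\le J$. For vertices $a,b$ of $T$, let $\mu(a,b)$ be the average of the point masses at the first $k$ vertices of the geodesic from $a$ to $b$, where $b$ is repeated if the geodesic is too short. Then $\mu$ is $G$-equivariant and $\|\mu(a,b)-\mu(a',b)\|_1\le2d(a,a')/k$. Define
\[q(y)=\frac1J\sum_{j=1}^J\mu(v_0,y_{B_j}).\]

Let $s\in\Sigma$ and $y'=sy$. The measure $s\cdot q(y)$ is within $2d/k$ of $\frac1J\sum_j\mu(v_0,y'_{sB_j})$. The vertices $y'_{B_0},\dots,y'_{B_{J+1}}$ lie in order on a geodesic starting at $v_0$. On this geodesic, $y'_{sB_j}$ lies between $y'_{B_{j-1}}$ and $y'_{B_{j+1}}$.

The integers $n_j=\min(k,d(v_0,y'_{B_j}))$ are nondecreasing, so $n_{j-1}=n_{j+1}$ for all but at most $2k$ values of $j$. When this equality holds, $\mu(v_0,y'_{sB_j})=\mu(v_0,y'_{B_j})$. Hence $\|s\cdot q(y)-q(sy)\|_1\le2d/k+4k/J\le\eta$. Take $p(h)=q(h\bar v_0)$, where $\bar v_0$ is the image of $v_0$ in $\bar T$.
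\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Fix $z=\sum_ga_g\otimes g\in\M_D\otimes\C[G]$ and $\eta>0$. Apply Lemma \ref{lem:tree} to each $T_i$, with $\Sigma$ the support of $z$, to obtain $\bar G_i$ and $p_i$. Put $H=\bar G_1\times\dots\times\bar G_m\times P$, and let $\psi:G\to H$ be the natural homomorphism. The $\bar G_i$ are exact and PFF, so $H$ is PFF.

Let $V$ be the product of the vertex sets of the $T_i$. For $h\in H$, let $p(h)$ be the product of the measures $p_i(h_i)$. Let $\kappa$ be the permutation representation of $G$ on $\ell^2(H\times V)$. The stabilizers of this action are amenable by hypothesis, so $\|\kappa(z)\|\le\|\lambda_G(z)\|$.

The isometry $J\delta_h=\delta_h\otimes\sqrt{p(h)}$ satisfies $\|\kappa(s)J-J\lambda_H(\psi(s))\|\le\sqrt{m\eta}$ for $s\in\Sigma$. Therefore
\[\|\lambda_H(\psi(z))\|\le\|\lambda_G(z)\|+\sqrt{m\eta}\,\sum_g\|a_g\|.\]
Replace $\lambda_H$ by a finite image representation far enough along a strongly converging sequence. Lemma \ref{lem:upper} then shows that $G$ is PFF.
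\end{proof}

\subsection{Proof of Corollary \ref{col:3mfd}}

\begin{proof}[Proof of Corollary \ref{col:3mfd}]
A compact manifold with nonempty boundary is a retract of its double, so we may assume the manifold $X$ is closed. After passing to a double cover we may assume it is orientable. Groups of 3-manifolds are residually finite, by \cite{He} and geometrization. They are exact, being built from linear groups by amalgams and HNN extensions. By the prime decomposition and closure under free products, it remains to treat aspherical $X$. See \cite{AFW} for these standard facts.

If $X$ is hyperbolic or has a hyperbolic JSJ piece, it carries a metric of nonpositive curvature \cite{Le}, and \cite[Corollary 1.4]{GKMP} applies. If $X$ is a Sol manifold, its group is amenable. If $X$ is Seifert fibred, its group has a cyclic normal subgroup whose quotient is virtually a surface group, and this quotient is PFF by \cite{LM}. Theorem \ref{thm:trees} with $m=0$ covers both of these cases.

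The remaining case is that of a non-geometric graph manifold. After passing to a finite cover, we may assume that each JSJ piece is a product $S_v\times\mathbb S^1$, with $S_v$ an orientable surface of genus at least two \cite[Lemma 2.1]{KL}. Give the interior of $S_v$ a complete hyperbolic metric of finite area. Choose simple closed geodesics $\alpha_v,\beta_v$ that fill it, so that every closed geodesic crosses at least one of them transversally.

Let $T_1$ be the tree dual to the JSJ tori together with the tori $\alpha_v\times\mathbb S^1$. Define $T_2$ in the same way using the $\beta_v$. The group $G=\pi_1(X)$ acts on both trees without inversions. The edge stabilizers are abelian, hence separable \cite{Ha}.

Let $v_i$ be a vertex of $T_i$, for $i=1,2$. Each $v_i$ determines a vertex of the JSJ tree, and $G_{v_1}\cap G_{v_2}$ fixes both of these vertices. If they are distinct, then $G_{v_1}\cap G_{v_2}$ fixes an edge of the JSJ tree and is abelian.

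If they coincide, then up to conjugacy $G_{v_1}\cap G_{v_2}\le\pi_1(S_v)\times\Z$ for some $v$. Its projection to $\pi_1(S_v)$ preserves a component of the complement of the lifts of $\alpha_v$ in $\mathbb H^2$, and likewise for $\beta_v$. These components are convex. The axis of a hyperbolic element of the projection would thus cross no lift of $\alpha_v$ or $\beta_v$, contrary to the choice of these curves. So the projection has no hyperbolic elements and is trivial or cyclic. Again $G_{v_1}\cap G_{v_2}$ is abelian.

Theorem \ref{thm:trees}, with $m=2$ and $P$ trivial, shows that $G$ is PFF.
\end{proof}

\end{document}
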